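# Generic pairs, ample generics and extreme amenability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no nontrivial non-archimedean Polish group is extremely amenable and has ample generics, answering a question of Kwiatkowska and Malicki. In fact, every diagonal conjugacy class of pairs in a nontrivial extremely amenable non-archimedean Polish group is meagre. We also answer their two related questions: every Polish group with a generic pair has ample generics, and there is a linearly ordered Fraïssé limit with ample generics. Finally, an ω-categorical NIP structure with a generic pair is stable.

## 1. Introduction

A Polish group $G$ acts on $G^n$ by diagonal conjugation. We call the orbits *classes*. A tuple is *generic* if its class is comeagre, and $G$ has *ample generics* if it has a generic $n$-tuple for every $n$. This property implies automatic continuity and the small index property [HHLS, KR].

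The group $G$ is *non-archimedean* if its open subgroups form a neighbourhood basis at $1$. It is *extremely amenable* if every continuous action on a nonempty compact Hausdorff space has a fixed point. For automorphism groups of Fraïssé limits, extreme amenability is equivalent to the Ramsey property for embeddings [KPT].

Kwiatkowska and Malicki [KM, §1] raised three questions, the first being their main problem. The trivial group is tacitly excluded.

1. Is there an extremely amenable non-archimedean Polish group with ample generics?
2. Does a generic $n$-tuple for some $n\ge2$ imply ample generics?
3. Is there a linearly ordered Fraïssé limit whose automorphism group has ample generics?

Question 1 is still listed as open in the recent paper [BHJN, §1].

### Previous results

The known obstructions concern particular structures, or classes satisfying additional amalgamation hypotheses.

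- Hodkinson showed that $\operatorname{Aut}(\mathbb Q,<)$ has no generic pair; see [T2, Sin].
- Slutsky [Sl] showed that all conjugacy classes are meagre for the ordered random graph and the ordered rational Urysohn space.
- Kwiatkowska and Malicki [KM] gave combinatorial conditions excluding generic pairs. Their results cover full order expansions of free amalgamation classes, precompact Ramsey expansions of homogeneous directed graphs, and the ordered boron tree.
- Kaplan, Rzepecki and Siniora [KRS] excluded generic pairs for the universal meet-tree, and asked for the correct generalization of these results. They also proposed studying, under the NIP assumption, Macpherson's question whether an ω-categorical structure with the strict order property can have ample generics.
- Bartoš, Kubiś, Kwiatkowska and Malicki [BKKM] recently excluded generic pairs for the generic two-sorted ultrametric space and its convexly ordered expansion.

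### New results

**Theorem A.** *Let $G$ be a nontrivial extremely amenable non-archimedean Polish group. For every $n\ge2$, all classes in $G^n$ are meagre. In particular, $G$ does not have ample generics.*

The theorem is sharp in two respects. The group $\operatorname{Aut}(\mathbb Q,<)$ is extremely amenable [P] and has a generic element [T1]. The connected group $L_0(S_\infty)$ is extremely amenable [PS] and has ample generics [KLM].

**Theorem B.** *Let $G$ be any Polish group. If the class of $(f,g)\in G^2$ is comeagre, respectively non-meagre, then so is the class of*
$$(f,\ gfg^{-1},\ \dots,\ g^{n-1}fg^{-(n-1)})\in G^n$$
*for every $n\geq1$. In particular, a Polish group with a generic pair has ample generics.*

**Theorem C.** *If a countable ω-categorical structure $M$ interprets an infinite linear order, possibly with parameters, then $\operatorname{Aut}(M)$ has no generic pair. In particular, this holds for every unstable ω-categorical NIP structure.*

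**Theorem D.** *There is a countable, linearly ordered, ultrahomogeneous relational structure whose automorphism group is nontrivial and has ample generics.*

Thus the answers to Questions 1, 2 and 3 are no, yes and yes. Theorem C answers the NIP form of Macpherson's question negatively.

### Method and credit

Our proof of Theorem A resembles the argument of Ibarlucía and Melleray [IM, §3] that full groups of minimal actions have no Polish group topology. They use commutation relations and Baire category to show that the action on each countable orbit would be locally constant. They then construct group elements incompatible with this.

We work with the conjugation action. Baire category makes the order type of a countable orbit locally constant near a generic tuple. The new step is to perturb a triple $(f,h,g)$ to $(f\alpha^2,h,g)$, where $\alpha$ commutes with $f$ and $h$. This leaves every $f^ihf^{-i}$ unchanged, which lets us control the perturbed orbit without any amalgamation hypothesis.

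Theorem B uses a folklore device, also recorded in [IM, §5]: intersect two comeagre conditions to produce a conjugating element. Theorem D follows the extension-and-amalgamation scheme of [HHLS, KR], also used in [IM, §6]. Using the order type of an orbit as an invariant goes back to the arguments for $(\mathbb Q,<)$ cited above. The sequence $g^ifg^{-i}$ is familiar from the Higman–Neumann–Neumann embedding theorem.

We use standard facts on Baire category from [Ke], and the theorems of Fraïssé and Ryll-Nardzewski from [Ho]. The last sentence of Theorem C also uses a theorem of Simon, stated in §5.

## 2. Non-meagre orbits

Let a Polish group $G$ act continuously on a Polish space $Y$. Call $y\in Y$ *locally generic* if its orbit is non-meagre. The next two lemmas are standard; compare [KR].

**Lemma 2.1.** *The following are equivalent.*

(a) *$y$ is locally generic.*

(b) *For every open neighbourhood $V$ of $1$, the set $V\cdot y$ is comeagre in some open neighbourhood of $y$.*

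(c) *For every open neighbourhood $V$ of $1$, the set $V\cdot y$ is somewhere dense.*

*Moreover, a dense non-meagre orbit is comeagre.*

*Proof.* Assume (a), and choose an open $W\ni1$ with $W^{-1}W\subseteq V$. Countably many translates of $W\cdot y$ cover the orbit, so $W\cdot y$ is non-meagre. Being analytic, it is comeagre in some nonempty open set $O$. Choose $w\in W$ with $w\cdot y\in O$. Then $V\cdot y\supseteq w^{-1}W\cdot y$ is comeagre in the neighbourhood $w^{-1}\cdot O$ of $y$. This proves (b), which clearly implies (c).

If (a) fails, cover the orbit by closed nowhere dense sets $F_k$. By the Baire category theorem, one of the closed sets $\{g:g\cdot y\in F_k\}$ contains a translate $gV$ of an open neighbourhood of $1$. Then $V\cdot y\subseteq g^{-1}\cdot F_k$, so (c) fails.

Finally, (b) shows that a non-meagre orbit is comeagre in an open set containing it. If the orbit is dense, so is this open set. ∎

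For tuples in $G$, local genericity refers to diagonal conjugation unless stated otherwise.

**Lemma 2.2.** *Let $(t_1,\dots,t_n)\in G^n$ be locally generic.*

(i) *Every subtuple is locally generic.*

(ii) *Let $Z$ be the centralizer of $\{t_1,\dots,t_{n-1}\}$. Then $t_n$ is locally generic for the conjugation action of $Z$ on $G$.*

*Proof.* Let $\Omega$ be the class of the tuple. Up to a permutation of coordinates, $\Omega$ is contained in the product of the class of the subtuple with a power of $G$. This gives (i).

The set $\Omega$ is analytic and non-meagre. By the Kuratowski–Ulam theorem, its section over some point of $G^{n-1}$ is non-meagre. That point is conjugate to $(t_1,\dots,t_{n-1})$, so the section over $(t_1,\dots,t_{n-1})$ is also non-meagre. This section is the $Z$-conjugacy class of $t_n$. ∎

## 3. Pairs suffice: proof of Theorem B

Define
$$\pi_n:G^2\to G^n,\qquad \pi_n(x,y)=(x,\ yxy^{-1},\ \dots,\ y^{n-1}xy^{-(n-1)}).$$
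This map is continuous and commutes with diagonal conjugation.

Suppose that $(f,g)$ is locally generic, and put $f_i=g^ifg^{-i}$. We show by induction that $\pi_n(f,g)$ is locally generic. The case $n=1$ is Lemma 2.2(i). Assume the statement for $n$. Then both
$$a=(f_0,\dots,f_{n-1})\quad\text{and}\quad b=(f_1,\dots,f_n)=g\cdot a$$
are locally generic.

Fix an open neighbourhood $V$ of $1$. By Lemma 2.1 there is an open set $O$ with
$$(f,g)\in O\subseteq\overline{V\cdot(f,g)}.$$
Choose an open $W\ni1$ such that
$$(vfv^{-1},\ v'gv^{-1})\in O\qquad\text{for all }v,v'\in W.$$
By Lemma 2.1 again, $W\cdot a$ is comeagre in an open set $P\ni a$, and $W\cdot b$ is comeagre in an open set $Q\ni b$. The open set
$$R=(P\times G)\cap(G\times Q)\subseteq G^{n+1}$$
contains $(f_0,\dots,f_n)$, so it is nonempty. The set
$$R'=\big((W\cdot a)\times G\big)\cap\big(G\times(W\cdot b)\big)$$
is comeagre in $R$.

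Let $(x_0,\dots,x_n)\in R'$. Choose $v,v'\in W$ with
$$(x_0,\dots,x_{n-1})=v\cdot a,\qquad (x_1,\dots,x_n)=v'\cdot b,$$
and put $y=v'gv^{-1}$. Then $yx_iy^{-1}=x_{i+1}$ for $i<n$, and $(x_0,y)\in O$. Hence
$$R'\subseteq\pi_{n+1}(O)\subseteq\overline{V\cdot\pi_{n+1}(f,g)}.$$
So $V\cdot\pi_{n+1}(f,g)$ is somewhere dense. Since $V$ was arbitrary, Lemma 2.1 completes the induction.

Now suppose that $(f,g)$ is generic, and let $\Omega_n$ be the class of $\pi_n(f,g)$. This class is non-meagre and dense in $\pi_n(G^2)$. By Lemma 2.1, it is comeagre whenever $\pi_n(G^2)$ is dense in $G^n$. This holds for $n=1$.

If $\Omega_n$ is comeagre, so is $(\Omega_n\times G)\cap(G\times\Omega_n)$. For every tuple in this intersection, some $y$ conjugates its first $n$ entries to its last $n$ entries. The intersection is therefore contained in $\pi_{n+1}(G^2)$, and so $\Omega_{n+1}$ is comeagre. ∎

## 4. Actions on linear orders

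Throughout this section, $G$ is a non-archimedean Polish group. An *ordered $G$-set* is a linearly ordered set $X$ on which $G$ acts by order-preserving bijections, with open point stabilizers. For $A\subseteq X$, write
$${\downarrow}A=\{x\in X: x\le y\text{ for some }y\in A\}.$$

For a finite set $S=S^{-1}\subseteq G$ containing $1$, put
$$\sigma_S(x)=\max\{sx:s\in S\}.$$
The map $\sigma_S$ is strictly increasing, and $\sigma_S(x)\ge x$. Since $S$ is symmetric, equality holds exactly when every element of $S$ fixes $x$.

**Definition.** A *ladder* in $X$ consists of such a set $S$, a point $a$ with $\sigma_S(a)>a$, an open subgroup $U\le G$ and an integer $r\ge0$, such that the points $x_k=\sigma_S^k(a)$ satisfy
$$u x_k\le x_{k+r}\qquad\text{for all }u\in U,\ k\ge0. \tag{1}$$

**Theorem 4.1.** *Suppose that $G$ has a locally generic pair. Then every ordered $G$-set on which $G$ acts nontrivially has a ladder.*

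We begin with local constancy of the order type of an orbit.

**Lemma 4.2.** *Let $t=(t_1,\dots,t_n)$ be locally generic, and let $a$ be a point of an ordered $G$-set. There is an open subgroup $U$ such that, for every $t'\in t_1U\times\dots\times t_nU$ and all group words $v,w$,*
$$v(t')a\le w(t')a\iff v(t)a\le w(t)a. \tag{2}$$

*Proof.* Each map $t'\mapsto w(t')a$ is locally constant. Hence the set of $t'$ satisfying (2) for all $v,w$ is closed. It contains every conjugate of $t$ by an element of the open stabilizer of $a$. By Lemma 2.1(b), it contains a neighbourhood of $t$. ∎

*Proof of Theorem 4.1.* Let $X$ be an ordered $G$-set with no ladder. We show that the action is trivial.

By Theorem B there is a locally generic triple $(f,h,g)$. By Lemma 2.2(i), the pair $(f,h)$ is locally generic too.

**Step 1.** *If $b\in X$ and $fb\ne b$, then ${\downarrow}(\langle f\rangle b)$ is not $h$-invariant.*

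Suppose that $C={\downarrow}(\langle f\rangle b)$ satisfies $hC=C$. Put $S=\{1,f^{\pm1},h^{\pm1}\}$ and $x_k=\sigma_S^k(b)$. All the $x_k$ lie in $C$.

Choose $e\in\{f,f^{-1}\}$ with $eb>b$. The sequence $b,eb,e^2b,\dots$ is cofinal in $C$. Let $y_k$ be its first term that is at least $x_k$. Either $y_k=b$ or $e^{-1}y_k<x_k$, and in both cases
$$x_k\le y_k\le x_{k+1}.$$
Consequently $hy_k\le x_{k+2}\le y_{k+2}$.

Let $U$ be given by Lemma 4.2 for $(f,h)$ and $b$. The points $y_k$ are obtained from $b$ using powers of $f$ alone. For $u\in U$, applying (2) to the pair $(f,hu)$ therefore gives $huy_k\le y_{k+2}$. Hence
$$ux_k\le uy_k\le h^{-1}y_{k+2}\le x_{k+4}$$
for all $u\in U$ and $k\ge0$. This is a ladder, a contradiction.

**Step 2.** *Let $K=\langle f^ihf^{-i}:i\in\mathbb Z\rangle$. Every $K$-invariant initial segment $D$ of $X$ is $f$-invariant.*

Suppose not. Initial segments are linearly ordered by inclusion, so $D\subsetneq eD$ for some $e\in\{f,f^{-1}\}$. Pick $b\in eD\setminus D$. Then $e^ib\in e^{i+1}D\setminus e^iD$ for all $i\in\mathbb Z$. It follows that $fb\ne b$ and
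$${\downarrow}(\langle f\rangle b)=\bigcup_{i\in\mathbb Z}e^iD.$$
Since $f$ normalizes $K$, each $e^iD$ is $K$-invariant. The union is therefore $h$-invariant, contradicting Step 1.

For Steps 3 and 4, fix an arbitrary $a\in X$ and put
$$S=\{1,f^{\pm1},h^{\pm1},g^{\pm1}\},\qquad x_k=\sigma_S^k(a).$$
Let $U$ be given by Lemma 4.2 for $(f,h,g)$ and $a$. Let $Z$ be the centralizer of $\{f,h\}$.

**Step 3.** *Every $\alpha\in Z\cap U$ satisfies $\alpha x_k\le x_{k+1}$ for all $k\ge0$.*

Suppose that $\alpha x>\sigma_S(x)$ for some $x=x_k$. Let $\Delta$ be the convex hull of the increasing sequence $(\alpha^ix)_{i\in\mathbb Z}$, and put
$$D={\downarrow}\Delta,\qquad E=D\setminus\Delta.$$
Both $D$ and $E$ are initial segments.

For $s\in\{f^{\pm1},h^{\pm1}\}$ we have $sx<\alpha x$ and $s^{-1}x<\alpha x$. Since $s$ commutes with $\alpha$, these inequalities give
$$\alpha^{i-1}x<s\alpha^ix<\alpha^{i+1}x\qquad(i\in\mathbb Z). \tag{3}$$
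Thus $f$, $h$ and $\alpha$ preserve each of $\Delta$, $D$ and $E$.

Put $f'=f\alpha^2\in fU$. By (3), $f'\alpha^ix>\alpha^{i+1}x$ for every $i$. Therefore
$$f'y>y\quad\text{and}\quad{\downarrow}(\langle f'\rangle y)=D\qquad\text{for every }y\in\Delta. \tag{4}$$

Let $\Gamma=\langle f',h,g\rangle$. We claim that the orbit $\Gamma a$ meets $\Delta$.

Since $\alpha$ commutes with $f$ and $h$, we have
$$(f')^ih(f')^{-i}=f^ihf^{-i}\qquad(i\in\mathbb Z).$$
So $K\le\Gamma$. By Step 2, the initial segment ${\downarrow}(\Gamma a)$ is $f$-invariant. It is also invariant under $h$ and $g$, so it contains $x=x_k$. As $x\notin E$, we obtain
$$\Gamma a\not\subseteq E. \tag{5}$$

Suppose that $\Gamma a$ misses $\Delta$. Since $a\le x$, we have $a\in E$. Let $y\in\Gamma a\cap E$. Then $(f')^{\pm1}y$ and $h^{\pm1}y$ lie in $E$. Moreover,
$$g^{\pm1}y<g^{\pm1}x\le\sigma_S(x)<\alpha x.$$
So the points $g^{\pm1}y$ lie in $\Gamma a\cap D$, and hence in $E$. Induction on word length gives $\Gamma a\subseteq E$, contradicting (5). This proves the claim.

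Choose a word $w$ with $b'=w(f',h,g)a\in\Delta$. By (4) and the $h$-invariance of $D$, we have $f'b'>b'$ and
$$\forall i\in\mathbb Z\ \ \forall\varepsilon\in\{1,-1\}\ \ \exists j\in\mathbb Z:\qquad h^\varepsilon(f')^ib'\le(f')^jb'.$$
Each of these inequalities compares two words in $(f',h,g)$ applied to $a$. By (2), they remain true when $f'$ is replaced by $f$ and $b'$ by $b=w(f,h,g)a$. Thus $fb>b$, and ${\downarrow}(\langle f\rangle b)$ is $h$-invariant. This contradicts Step 1.

**Step 4.** *The elements $f,h,g$ fix $a$.*

For $\alpha\in Z\cap U$, Step 3 applied to $\alpha^{-1}$ and to $\alpha$ gives
$$\alpha g\alpha^{-1}x_k\le\alpha gx_{k+1}\le\alpha x_{k+2}\le x_{k+3}.$$
So the closed set
$$T=\{g'\in G: g'x_k\le x_{k+3}\text{ for all }k\ge0\}$$
contains every conjugate of $g$ by an element of $Z\cap U$. By Lemma 2.2(ii) and Lemma 2.1(b), applied to the Polish group $Z$, the set $T$ contains $gU'$ for some open subgroup $U'\le G$. Hence
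$$ux_k\le g^{-1}x_{k+3}\le x_{k+4}\qquad(u\in U',\ k\ge0).$$
Since there is no ladder, $\sigma_S(a)=a$. This proves Step 4.

**Conclusion.** As $a$ was arbitrary, $f$ belongs to the kernel $N$ of the action. This closed normal subgroup contains the non-meagre conjugacy class of $f$. It therefore has nonempty interior, and so is open.

If some $s\in G$ moved a point $a$, then $S=\{1,s^{\pm1}\}$, the point $a$, the subgroup $N$ and $r=0$ would form a ladder. So the action is trivial. ∎

## 5. Proofs of Theorems A and C

A ladder lets us colour points by their approximate height modulo an integer. This is a standard way to obstruct a Ramsey property.

**Lemma 5.1.** *If some ordered $G$-set has a ladder, then $G$ is not extremely amenable.*

*Proof.* Let $S,a,U,r$ be a ladder. Write $\sigma=\sigma_S$, $x_k=\sigma^k(a)$ and $C={\downarrow}\{x_k:k\ge0\}$. The set $C$ has no maximum. By (1) and the definition of $\sigma$, it is invariant under the open subgroup $H=\langle S\cup U\rangle$.

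We first construct a compact $H$-space without fixed points. For $x\in C$, put
$$d(x)=\min\{k\ge0:x\le x_k\},\qquad \rho(x)=\min_{u\in U}d(ux).$$
The function $\rho$ is $U$-invariant, and (1) gives $d(x)-r\le\rho(x)\le d(x)$. If $x>a$, then $d(\sigma(x))=d(x)+1$, because $\sigma$ is strictly increasing. Therefore
$$1\le\rho(\sigma^{r+1}(x))-\rho(x)\le2r+1\qquad(x\in C,\ x>a). \tag{6}$$

Let $m=2r+2$. The group $H$ acts continuously by left translation on the compact space $(\mathbb Z/m\mathbb Z)^{H/U}$. For $x\in C$, define a point $\chi_x$ of this space by
$$\chi_x(hU)=\rho(h^{-1}x)\bmod m.$$
Then $h\cdot\chi_x=\chi_{hx}$. The set
$$Y=\bigcap_{y\in C}\overline{\{\chi_x:x\in C,\ x>y\}}$$
is the intersection of a chain of nonempty compact sets, so it is nonempty and compact. It is $H$-invariant because $H$ acts on $C$ by order automorphisms.

We have $\sigma^{r+1}(x)\in S^{r+1}x$. By (6), every $\chi_x$ with $x>a$ is therefore nonconstant on the finite set $\{sU:s\in S^{r+1}\}$. This is a closed condition, so it holds throughout $Y$. An $H$-fixed function on $H/U$ is constant. Hence $Y$ has no $H$-fixed point.

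It remains to pass from $H$ to $G$ by the usual coinduction. Let
$$\widehat Y=\{\varphi\in Y^G:\varphi(hz)=h\cdot\varphi(z)\text{ for all }h\in H,\ z\in G\}.$$
This is a nonempty compact space, and $G$ acts on it by $(g\cdot\varphi)(z)=\varphi(zg)$. The action is jointly continuous. Indeed, fix $z$ and $g_0$. For $g$ near $g_0$, the element $zgg_0^{-1}z^{-1}$ lies in $H$, and
$$\varphi(zg)=(zgg_0^{-1}z^{-1})\cdot\varphi(zg_0).$$
A $G$-fixed point of $\widehat Y$ would be a constant function whose value is fixed by $H$. There is no such function. ∎

*Proof of Theorem A.* Since $G$ is nontrivial and non-archimedean, it has a proper open subgroup $V$. The group $G$ acts continuously on the compact space of linear orders on $G/V$, so it fixes one of them. This makes $G/V$ an ordered $G$-set with nontrivial action.

By Lemma 5.1, this ordered $G$-set has no ladder. By Theorem 4.1, $G$ has no locally generic pair. By Lemma 2.2(i), it has no locally generic $n$-tuple for any $n\ge2$. ∎

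*Proof of Theorem C.* Let $X$ be an infinite linear order interpreted in $M$ over a finite set $A$. Let $H$ be the pointwise stabilizer of $A$, an open subgroup of $\operatorname{Aut}(M)$. Then $X$ is an ordered $H$-set.

By the Ryll-Nardzewski theorem, every open subgroup of $H$ has finitely many orbits on $X$. In particular, the action is nontrivial. It also has no ladder, since (1) would put the points $x_0,x_{r+1},x_{2(r+1)},\dots$ in pairwise distinct $U$-orbits. By Theorem 4.1, $H$ has no locally generic pair.

A comeagre class in $\operatorname{Aut}(M)^2$ would meet the open set $H^2$. By Lemma 2.1(b) with $V=H$, a pair in the intersection would be locally generic in $H$. This proves the first assertion.

The second assertion follows from Simon's theorem [Sim] that every unstable ω-categorical NIP theory interprets, with parameters, an infinite linear order. ∎

## 6. An ordered structure with ample generics

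A finite linear order has no nontrivial automorphisms, so the usual method of extending partial automorphisms within finite structures is unavailable. We use finitely generated infinite structures instead.

An *ordered magma* is a linearly ordered set, possibly empty, with a binary operation $*$. No compatibility between the order and the operation is required. Embeddings are strictly increasing homomorphisms.

**Amalgams.** Let $B$ and $C$ be ordered magmas that intersect in a common substructure $A$. Define $B\sqcup_A C$ on the set $B\cup C$, extending both structures, as follows. For $b\in B\setminus A$ and $c\in C\setminus A$, put $b*c=b$ and $c*b=c$. Declare $c<b$ if $c<a<b$ for some $a\in A$, and $b<c$ otherwise.

This is a linear order: within each cut of $A$, it places the elements of $B$ before those of $C$. If $B$ and $C$ are finitely generated, so is the amalgam. Automorphisms of $B$ and $C$ that restrict to the same automorphism of $A$ combine to an automorphism of the amalgam.

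**Lemma 6.1.** *Let $A$ be a finitely generated ordered magma, and let $p_1,p_2$ be isomorphisms between substructures of $A$. There is a finitely generated ordered magma $B\supseteq A$ with automorphisms extending $p_1$ and $p_2$.*

*Proof.* An isomorphism between substructures of an ordered magma extends to an embedding of the whole magma into a larger one. To see this, amalgamate the magma with a copy of itself along the given isomorphism.

Apply this observation in turn to $p_1,p_1^{-1},p_2,p_2^{-1}$ and to their successive extensions, and take the union. We obtain an ordered magma $A'\supseteq A$ with automorphisms extending $p_1,p_2$. They define an action of the free group $F=\langle s_1,s_2\rangle$ on $A'$. Shrinking $A'$, assume that it is generated by the $F$-translates of $A$.

Free groups are bi-orderable, so fix a bi-invariant linear order on $F$. Let $B=A'\sqcup F$, with $F$ placed above $A'$. Extend the operation by
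$$w*x=w(x),\qquad x*w=x,\qquad w*w'=ww'\qquad(x\in A',\ w,w'\in F).$$
Then $B$ is generated by $s_1^{\pm1},s_2^{\pm1}$ together with a finite generating set of $A$.

Let $v\in F$ act on $A'$ as before and on $F$ by conjugation. This preserves the order. It also preserves the operation, the only case that is not immediate being
$$v(w*x)=(vw)(x)=(vwv^{-1})*v(x).$$
The actions of $s_1$ and $s_2$ are the required automorphisms. ∎

*Proof of Theorem D.* Start with the two-element ordered magma satisfying $x*y=x$. Build an isomorphism-closed class $\mathcal K$ by closing, in ω steps, under three operations:

- taking finitely generated substructures;
- forming amalgams over finitely generated substructures;
- adding one extension as in Lemma 6.1 for each pair of isomorphisms between finitely generated substructures of a member.

A finitely generated magma is countable and has countably many finitely generated substructures. There are only countably many embeddings between two finitely generated magmas. Thus $\mathcal K$ has countably many isomorphism types.

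By Fraïssé's theorem for finitely generated structures [Ho, §7.1], there is a countable ordered magma $M$ with the following properties.

- Its finitely generated substructures are, up to isomorphism, the members of $\mathcal K$.
- Every isomorphism between finitely generated substructures extends to an automorphism of $M$.
- If $A\subseteq M$ is finitely generated and $A\subseteq B\in\mathcal K$, then $B$ embeds in $M$ over $A$.

The group $G=\operatorname{Aut}(M)$ is nontrivial, since the initial two-element magma has two isomorphic one-point substructures. We show that $G$ has a generic pair.

A *system* is a pair $(A,p)$ with $A\in\mathcal K$ and $p\in\operatorname{Aut}(A)^2$. When $A\subseteq M$, let
$$[A,p]=\{t\in G^2:t|_A=p\}.$$
This set is nonempty. It is clopen because $A$ is finitely generated. We need the following fact.

(∗) *Every nonempty open set $O\subseteq G^2$ contains some $[B,q]$, where $B$ contains any prescribed finite subset of $M$.*

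Indeed, take $t\in O$. Enlarge the prescribed set to a finite set $P$ such that every pair agreeing with $t$ on $P$ lies in $O$. Let $A$ be generated by $P\cup t_1P\cup t_2P$. The restrictions of $t_1,t_2$ to the substructure generated by $P$ extend to automorphisms $q_1,q_2$ of some $B\in\mathcal K$ containing $A$. Embedding $B$ in $M$ over $A$ proves (∗).

Call $t\in G^2$ *rich* if it satisfies two conditions.

(i) Every finite subset of $M$ lies in a finitely generated substructure $A$ with $t_1A=t_2A=A$.

(ii) Whenever $t\in[A,p]$ and $(B,q)$ is a system extending $(A,p)$, there is an embedding $e:B\to M$ over $A$ with $eq_i=t_ie$ for $i=1,2$.

By (∗), condition (i) defines a comeagre set. Condition (ii) consists of countably many open requirements, one for each $(A,p)$ and each isomorphism type of $(B,q)$ over it.

Each of these requirements is dense. It holds trivially outside $[A,p]$. By (∗), a nonempty open subset of $[A,p]$ contains some $[C,q']$, where $(C,q')$ extends $(A,p)$. Combine $q$ and $q'$ on $B\sqcup_AC$, embed this amalgam in $M$ over $C$, and extend the two automorphisms to $M$. The resulting pair lies in $[C,q']$ and meets the requirement. Hence the rich pairs form a comeagre set.

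Any two rich pairs $t,t'$ are conjugate, by back-and-forth. Consider the isomorphisms that intertwine $t$ and $t'$ and map a finitely generated $t$-invariant substructure onto a $t'$-invariant one. The empty map is such an isomorphism. Condition (i) for $t$ and condition (ii) for $t'$ allow us to extend any of them to include a given point in its domain. The symmetric statement holds for its range.

So $G$ has a generic pair, and by Theorem B it has ample generics.

Finally, keep the order on $M$ and replace $*$ by one relation for each $G$-orbit of finite tuples. The resulting relational structure is ultrahomogeneous and has automorphism group $G$. ∎

By Theorem C, no infinite structure as in Theorem D is ω-categorical. In particular, the relational language cannot be finite.
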